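# On the non-intersection probability of many random walks in four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Four is the critical dimension for intersections of random walk paths. Duplantier predicted in 1988 that $k$ independent walks on $\mathbb Z^4$ reach distance $R$ without meeting with probability of order $(\log R)^{-k(k-1)/4}$. We prove this for every fixed $k$, with a convergent prefactor, and we determine the law that replaces it when $k$ grows with $R$. Uniformly in $2\le k\le \exp((\log R)^{1/20})$, the logarithm of the probability is asymptotic to $-\frac{k(k-1)}4F(k/\log R)$ for an explicit function $F$. For $k\gg\log R$ this becomes $-\frac98k^{4/3}(\log R)^{2/3}$.

## 1. Introduction

The intersection problem for random walks on $\mathbb Z^4$ is one of the simplest models in which logarithmic corrections at a critical dimension can be computed. Its rigorous study, partly motivated by the $\varphi^4$ field theory, goes back to [L82, A85, FF85]. The monograph [L91] gives a full account.

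Let $S^1,\dots,S^k$ be independent simple random walks on $\mathbb Z^4$, started from $\mathbf x=(x_1,\dots,x_k)$. Write $B(x,r)=\{y\in\mathbb Z^4:|y-x|<r\}$ and $B(r)=B(0,r)$. Let $\tau^i(R)$ be the exit time of $S^i$ from $B(R)$. We consider
$$
p_{\mathbf x}(R):=\mathbb P\big(S^1[0,\tau^1(R)],\dots,S^k[0,\tau^k(R)]\text{ are pairwise disjoint}\big),
\qquad p_k(R):=\max_{\mathbf x\in B(k)^k}p_{\mathbf x}(R).
$$
The maximum removes starting configurations in which the walks block one another. For two walks, Lawler obtained the sharp asymptotics.

**Theorem 1.1** ([L92]). *For two walks started at the origin, there is $c>0$ such that*
$$
\mathbb P\big(S^1[1,\tau^1(R)]\cap S^2[0,\tau^2(R)]=\emptyset\big)\sim c(\log R)^{-1/2}.
$$

By a non-rigorous renormalisation argument, Duplantier [D88] obtained the decay $(\log R)^{-k(k-1)/4}$ for $k$ walks. This is what one would get if the $\binom k2$ pairs were independent. In the plane, the dependence of the exponent on $k$ is known exactly [LSW01]. In three dimensions no formula is known; see [SLLLD26] for recent numerical values.

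Here we determine the dependence on $k$ in four dimensions, including the range where the pairs are far from independent. For $\lambda>0$ define $\mu=\mu(\lambda)>1$ and $F(\lambda)$ by
$$
\mu^3-\mu=\lambda,\qquad
F(\lambda):=\log\frac{\mu^2}{\mu^2-1}+\frac{4}{\mu(\mu+1)}-\frac1{2\mu^2}. \tag{1.1}
$$
Throughout, $L:=\log R$.

**Theorem 1.2.** *As $R\to\infty$, uniformly in $2\le k\le\exp(L^{1/20})$,*
$$
-\log p_k(R)=(1+o(1))\,\frac{k(k-1)}4\,F\Big(\frac kL\Big).
$$

We have $F(\lambda)=\log\frac1\lambda+\frac32+O(\lambda)$ as $\lambda\to0$, and $F(\lambda)\sim\frac92\lambda^{-2/3}$ as $\lambda\to\infty$. Hence, in the range of the theorem,
$$
-\log p_k(R)\sim
\begin{cases}
\frac{k(k-1)}4\log\frac Lk, & k\ll L,\\[2pt]
\frac98\,k^{4/3}L^{2/3}, & k\gg L.
\end{cases}
$$
In particular, Duplantier's formula gives the correct logarithmic asymptotics exactly when $k=L^{o(1)}$. For fixed $k$ we prove his prediction in a sharper form, for any pattern of forbidden intersections.

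**Theorem 1.3.** *Fix $k$, starting points $\mathbf x$, and the edge set $\mathcal E$ of a simple graph on $\{1,\dots,k\}$. There is a constant $c(\mathcal E,\mathbf x)\ge0$ such that*
$$
L^{|\mathcal E|/2}\;\mathbb P\big(S^u[0,\tau^u(R)]\cap S^v[0,\tau^v(R)]=\emptyset\ \text{ for all }\{u,v\}\in\mathcal E\big)\longrightarrow c(\mathcal E,\mathbf x).
$$
*The constant is positive unless the probability vanishes for large $R$. In particular, $p_k(R)\sim c_kL^{-k(k-1)/4}$ with $c_k>0$.*

Besides Theorem 1.1, the case of one walk avoiding two others is classical [L91]. We know of no earlier proof for the complete graph with $k\ge3$. Our proof of Theorem 1.3 extends the scale-by-scale method of [L92].

Theorem 1.2 needs different arguments, because the walks change their behaviour in order to avoid each other. The following heuristic explains the formula. At radius $e^s$, two free walks meet at rate $1/(2s)$ per unit of $s$. Suppose that a walk moves outwards $\mu$ times faster than usual. It then pays relative entropy $(\mu-1)^2/(2\mu)$ per unit of $s$, and its occupation density is divided by $\mu$. The total cost per unit of $s$ should therefore be
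$$
\min_{\mu\ge1}\Big\{k\frac{(\mu-1)^2}{2\mu}+\frac{k^2}{4s\mu^2}\Big\}, \tag{1.2}
$$
and the minimiser is $\mu(k/s)$.

For the lower bound on $p_k(R)$ we implement this strategy. We condition on a fine skeleton of the walks. After that, intersections between the remaining bridges are nearly independent, and the Lovász local lemma [EL75] loses only a factor $1+o(1)$ in the exponent.

For the upper bound we must exclude every other strategy. We expose the walks one at a time and record how much room is left for the next one, in the spirit of the Kleitman–Winston method for counting independent sets [KW82]. The room is measured by a quadratic functional that contains a Laplace multiplier. Optimising the multiplier gives the convex dual of (1.2).

We do not expect the restriction $\log k\le L^{1/20}$ to be optimal. We also do not obtain $p_k(R)$ up to a factor $1+o(1)$ when $k$ grows. Related questions for collision times of many planar walks are studied in [CZ23, Li26].

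The answer has a counterpart in field theory. If $\gamma(s)$ denotes the value of (1.2), then $1+\gamma(s)/k=(3\mu^2+1)/(4\mu)$. This is the semiclassical scaling dimension per unit charge of the operator $\varphi^k$, computed in [BCMR19] (see also [W19]), evaluated at a coupling proportional to $1/s$. The power $4/3$ is the large charge exponent $d/(d-1)$ of [HORW15]. Theorem 1.2 thus establishes this crossover in a lattice model. No field theory is used in the proofs.

Section 2 collects facts about the rate function and about two walks. Sections 3 and 4 prove the upper and lower bounds on $p_k(R)$ when $k\to\infty$. Section 5 proves Theorem 1.3, which also covers bounded $k$ in Theorem 1.2. The uniformity in Theorem 1.2 then follows by passing to subsequences.

## 2. Auxiliary results on the rate function and on two walks

The letters $c,C$ denote positive constants that may change from line to line. In Sections 2–4, limits involving $k$ are taken along any sequence with $k\to\infty$ and $\log k\le L^{1/20}$.

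### 2.1. The rate function

Put $\mu_s:=\mu(k/s)$. The equation $\mu_s^3-\mu_s=k/s$ gives
$$
\gamma(s)=k\frac{(\mu_s-1)^2}{2\mu_s}+\frac{k^2}{4s\mu_s^2}
=k(\mu_s-1)-\frac s4(\mu_s^2-1)^2
=k\frac{(\mu_s-1)(3\mu_s-1)}{4\mu_s}. \tag{2.1}
$$
Thus $\gamma$ is decreasing, and $\frac12k(\mu_s-1)\le\gamma(s)\le k(\mu_s-1)$. We also have
$$
\mu_s-1\asymp\min\{k/s,(k/s)^{1/3}\},\qquad
0\le-\frac{d\mu_s}{ds}=\frac{\mu_s(\mu_s+1)}{3\mu_s^2-1}\cdot\frac{\mu_s-1}s\le\frac{\mu_s-1}s. \tag{2.2}
$$
Substituting $s=k/(\mu^3-\mu)$ and using partial fractions, we get
$$
I:=\int_0^L\gamma(s)\,ds
=\frac{k^2}4\int_{\mu_L}^\infty\frac{(3\mu-1)(3\mu^2-1)}{\mu^3(\mu-1)(\mu+1)^2}\,d\mu
=\frac{k^2}4F\Big(\frac kL\Big).
$$
So when $k\to\infty$ we have to prove $-\log p_k(R)\sim I$. Set $s_0:=\min\{k,L\}^{1/2}$. By (2.2) and the monotonicity of $\gamma$,
$$
(\log k)^9=o(s_0),\qquad I\ge ck^{4/3}s_0^{4/3},\qquad
\int_0^{s_0}\gamma+\int_{L-C}^{L+C}\gamma=o(I). \tag{2.3}
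$$

### 2.2. Random walk estimates

Let $\mathsf P$ be the transition operator of simple random walk and $q_t(x)=\mathbb P_0(S_t=x)$. Let $G=\sum_tq_t$ and $H_A=\min\{t\ge0:S_t\in A\}$. We use the following standard bounds [L91, LL10], in which $|e|=1$:
$$
G(x)\le\frac C{1+|x|^2},\qquad q_t(x)\le\frac C{t^2},\qquad
\mathbb P_0\big(\max_{u\le t}|S_u|\ge a\big)\le Ce^{-ca^2/t},
$$
$$
\sum_y|q_t(y)-q_{t+1}(y+e)|\le Ct^{-1/2}. \tag{2.4}
$$
We also use the local limit theorem [L91, Proposition 1.2.5]: uniformly over $|x|\le t^{3/5}$ of the same parity as $t$,
$$
q_t(x)=(1+o(1))\frac8{\pi^2t^2}e^{-2|x|^2/t}. \tag{2.5}
$$

For a finite set $A$, let $\mathbf e_A(z)=\mathbf 1_A(z)\,\mathbb P_z(S_t\notin A\ \forall t\ge1)$ be its equilibrium measure, with total mass $\operatorname{cap}A$. If $A'\subset A$, then $\mathbf e_A\le\mathbf e_{A'}$ on $A'$. A walk from $y$ makes its last visit to $A$ at time $t$ and at the site $z$ with probability $q_t(z-y)\mathbf e_A(z)$. In particular,
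$$
\mathbb P_y(H_A<\infty)=\sum_zG(z-y)\mathbf e_A(z). \tag{2.6}
$$

The numerical constants in Theorem 1.2 come from the following law of large numbers.

**Proposition 2.1** ([C17, ASS19]). *As $n\to\infty$, $\ \frac{\log n}n\operatorname{cap}S[0,n]\to\frac{\pi^2}8$ in $L^2$.*

For independent walks $S,S'$ from the origin, let $J_{t,t'}(z):=\mathbb P\big(S[0,t]\cap(z+S'[0,t'])\ne\emptyset\big)$.

**Lemma 2.2.** *Let $t,t'$ be independent integer times, possibly deterministic, both with mean $n$. As $n\to\infty$,*
$$
\mathbb E\sum_zJ_{t,t'}(z)\le(1+o(1))\frac{\pi^2n^2}{8\log n}.
$$

**Proof.** Let $m=\lfloor n/\log^2n\rfloor$ and $N=\lfloor n/\log n\rfloor$, and let $|A|\le m+1$. From any starting point, the probability of visiting $A$ after time $N$ is at most $Cm/N=o(1)$. By the strong Markov property, $\mathbb P_z(H_A\le t')$ is therefore at most $1+o(1)$ times the probability that the last visit to $A$ occurs in $[0,t'+N]$. Summing over $z$ gives
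$$
\sum_z\mathbb P_z(H_A\le t')\le(1+o(1))(t'+N+1)\operatorname{cap}A.
$$
Cover $S[0,t]$ by at most $t/m+1$ segments of duration $m$. Apply this bound to each of them and use Proposition 2.1. ∎

The last estimate concerns bridges, that is, walks with prescribed duration and endpoints.

**Lemma 2.3.** *Let $n$ be large and $\log\log n\le D\le\sqrt{\log n}$. Let $X,X'$ be independent bridges with durations $t,t'\in[ne^{-D},ne^D]$ and displacements at most $\sqrt{Dt}$ and $\sqrt{Dt'}$. Suppose that each endpoint of $X$ is at distance at least $\sqrt n\,e^{-D}$ from each endpoint of $X'$. Then the bridges intersect with probability at most $CD/\log n$.*

**Proof.** By time reversal it suffices to consider intersections of the first halves. Put $m=\lfloor\sqrt n\rfloor$ and $u_0=ne^{-3D}$. By (2.5), the law of $X$ up to time $2t/3$ has density at most $Ce^{2D}$ with respect to simple random walk. Hence, outside an event of probability $O(1/\log n)$, the following statements and their analogues for $X'$ hold:

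(a) $|X_u-X_0|<\frac12\sqrt n\,e^{-D}$ for $u\le u_0+m$;

(b) $|X_v-X_u|\le n^{0.01}\sqrt{v-u}$ for $u\le v\le2t/3$.

By (a), an intersection must involve segments $X[im,(i+1)m]$ and $X'[jm,(j+1)m]$ with $im\le t/2$, $jm\le t'/2$ and $m\max\{i,j\}\ge u_0$.

Let $w=X_t-X_0$ and $u\le t/2$. Let $y$ be a possible value of $X_u-X_0$ with $|y|\le n^{0.01}\sqrt u$, and let $|z|\le n^{0.26}$. From (2.5),
$$
\frac{q_{t-u-m}(w-y-z)}{q_{t-u}(w-y)}\le C,
\qquad\text{and, if }u\ge u_0,\qquad
\frac{q_u(y)q_{t-u}(w-y)}{q_t(w)}\le\frac C{u^2}.
$$
The second bound uses $|y|^2/u+|w-y|^2/(t-u)\ge|w|^2/t$.

On (b), the first bound lets us replace each segment, given its starting point, by a free walk. The second controls the starting point of the segment with the larger index. So the probability that (b) holds and the two segments meet is at most
$$
\frac C{(m\max\{i,j\})^2}\sum_zJ_{m,m}(z)\le\frac C{\max\{i,j\}^2\log n}.
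$$
Sum this over $u_0\le m\max\{i,j\}\le ne^D$. ∎

## 3. Upper bound

The upper bound rests on an estimate for a single spherical shell.

**Proposition 3.1.** *For every $\varepsilon>0$ there is $M$ such that the following holds for large $k$ and all $s\ge s_0$. Put $r=e^s$ and $r'=re^{(M+2)/\mu_s}$. If $r\le|x_i|\le r+1$ for all $i$, then*
$$
-\log p_{\mathbf x}(r')\ge(1-\varepsilon)\,\gamma(s)\log(r'/r).
$$

**Proof of the upper bound in Theorem 1.2.** Define $s_{j+1}=s_j+(M+2)/\mu_{s_j}$ for $j\ge0$, and note that $e^{s_0}>k$. Apply the strong Markov property to each walk at its exit times from the balls $B(e^{s_j})$. Since $\gamma$ is decreasing, Proposition 3.1 and (2.3) give
$$
-\log p_k(R)\ge(1-\varepsilon)\int_{s_0}^{L-M-2}\gamma(s)\,ds=(1-\varepsilon-o(1))\,I.\qquad∎
$$

We now prove the proposition. All $o(1)$ terms below are uniform in $s\ge s_0$.

### 3.1. The multiplier

Write
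$$
\mu=\mu_s,\qquad \ell=r/\mu,\qquad \theta=1-1/\mu,\qquad g=\frac{\pi^2}{16s},\qquad \tau=\tau(r').
$$
By (2.2) and (2.3), $\log\ell\sim s$ and $\theta\asymp\min\{1,k/s\}$. In particular $g=o(\theta)$.

Choose a smooth function $\chi$ that vanishes on $[M+1,\infty)$ and satisfies $\mathbf 1_{[0,M]}\le\chi'\le\mathbf 1_{[-1,M+1]}$. We take its second and third derivatives bounded independently of $M$. Define functions on $\mathbb R^4$ by
$$
w(x):=\exp\big(\theta\chi(\mu\log(|x|/r))\big),\qquad U:=\frac{(\Delta w)_+}{8w}.
$$
A direct computation gives
$$
|x|^2\,\Delta w/w=(\mu-1)^2\chi'^2+2(\mu-1)\chi'+\mu(\mu-1)\chi''.
$$
Thus $U=(\mu^2-1)/(8|x|^2)$ where the argument of $\chi$ lies in $[0,M]$. In the two adjacent layers $U$ is at most a constant times this, and elsewhere it vanishes. Since the unit sphere has area $2\pi^2$, for large $k$ we obtain
$$
\frac1{2g}\sum_{x\in\mathbb Z^4}U(x)^2\le\frac s4(\mu^2-1)^2\,\frac{M+C}\mu. \tag{3.1}
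$$
The support of $U$ is at distance at least $\ell$ from the complement of $B(r')$. Moreover, by Taylor's formula,
$$
0\le1-w\le(M+2)\theta,\qquad |\nabla w|\le\frac{C\theta}\ell,\qquad
U\le\frac{C\theta}{\ell^2},\qquad \mathsf Pw-w\le Uw+\frac{C\theta}{\ell^3}. \tag{3.2}
$$

Let $K$ and $1/\eta$ be large integers, to be fixed later. We use four time scales,
$$
m=\lfloor\eta^3\ell^2\rfloor,\qquad n=m/\eta,\qquad N=n/\eta,\qquad T=KN/\eta\sim K\ell^2.
$$
For $A\subset\mathbb Z^4$ define
$$
h_A(y):=\frac1n\mathbb P_y(H_A<n\wedge\tau),\qquad f_A:=(U-h_A)_+,\qquad
\Phi(A):=\frac1{2g}\sum_yf_A(y)^2.
$$
The functional $\Phi$ is non-negative and decreasing in $A$. Think of $A$ as the union of the paths exposed so far. A new walk is killed by $A$ at rate $h_A$, and we will show that it decreases $\Phi$ at rate $f_A$. The sum of these rates is at least $U$, whatever $A$ is.

Fix $A$ and a point $x$ with $r\le|x|\le r+1$. Write $f=f_A$, and set
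$$
\bar f:=\frac1n\sum_{u=m}^{n-1}\mathsf P^uf,\qquad Y_t:=\sum_{u<t\wedge\tau}\bar f(S_u).
$$
The next two lemmas are uniform in $A$ and $x$. Their $o(1)$ terms are for fixed $M,K,\eta$.

### 3.2. Adding one walk

**Lemma 3.2.** *We have*
$$
\mathbb E_x\big[e^{-Y_T};H_A\ge\tau\big]\le w(x)+\theta\big(C_MK^{-1/2}+CK\eta^{1/4}+o(1)\big).
$$

**Proof.** Let $\sigma=N\wedge\tau$. We first show that for $y\in B(r')$ and large $k$,
$$
\mathbb E_y\big[e^{-Y_N}w(S_\sigma);H_A\ge\sigma\big]\le w(y)+C\theta\eta^{5/4}. \tag{3.3}
$$
Write $\langle\varphi\rangle=\mathbb E_y\sum_{t<\sigma}\varphi(S_t)$ and $v=U-f=\min\{U,h_A\}$. By (3.2), $N\|U\|_\infty\le C\theta\eta$ and
$$
\mathbb E_yw(S_\sigma)\le w(y)\big(1+\langle U\rangle\big)+C\theta\eta^{3/2}. \tag{3.4}
$$
For $u<n$ we have $\langle\mathsf P^uf\rangle=\mathbb E_y\sum_{t<\sigma}f(S_{t+u})\ge\langle f\rangle-n\|f\|_\infty$. Hence
$$
\mathbb E_yY_N\ge\langle f\rangle-C\theta\eta^2. \tag{3.5}
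$$

Next let $a=\mathbb P_y(H_A<\sigma)$. For $t\le N-n$, the Markov property gives
$$
\mathbb P_y\big(t\le H_A<(t+n)\wedge\tau\big)
=n\,\mathbb E_y[h_A(S_t);t<\tau,\,H_A\ge t]
\ge n\,\mathbb E_y[v(S_t);t<\tau]-n\|v\|_\infty a.
$$
The left-hand sides sum to at most $na$. Therefore $a\ge\langle v\rangle-n\|v\|_\infty-N\|v\|_\infty a$, which yields
$$
a\ge\langle v\rangle-C\theta\eta^2. \tag{3.6}
$$

Using extra randomness, choose an event $E\subset\{H_A<\sigma\}$ of probability $\min\{a,\langle v\rangle\}$. Put $Z=1-\mathbf 1_{E^c}e^{-Y_N}\in[0,1]$. Then
$$
\mathbf 1_E+Y_N-Y_N^2-\mathbf 1_EY_N\le Z\le\mathbf 1_E+Y_N.
$$
By (3.5) and (3.6), $\langle U\rangle-C\theta\eta^2\le\mathbb EZ\le C\theta\eta$. By Hölder's inequality, the left-hand side of (3.3) is at most
$$
\mathbb E_y[(1-Z)w(S_\sigma)]\le\mathbb E_yw(S_\sigma)-w(y)\mathbb EZ+(\mathbb EZ)^{3/4}\,\|w(S_\sigma)-w(y)\|_4.
$$
The last norm is at most $C\theta\sqrt\eta$. Together with (3.4), this proves (3.3).

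Iterating (3.3) over the $K/\eta$ intervals of length $N$ in $[0,T]$ gives
$$
\mathbb E_x\big[e^{-Y_T}w(S_{T\wedge\tau});H_A\ge T\wedge\tau\big]\le w(x)+CK\theta\eta^{1/4}.
$$
Finally, $1-w(S_{T\wedge\tau})\le(M+2)\theta\,\mathbf 1_{\{\tau>T\}}$. On $\{\tau>T\}$, the displacement of the walk in the direction $x/|x|$ stays below $r'-r\le C_M\ell$ up to time $T$. By the invariance principle, this has probability at most $C_MK^{-1/2}+o(1)$. ∎

**Lemma 3.3.** *Let $\mathcal D:=\Phi(A)-\Phi(A\cup S[0,\tau))\ge0$. Then*
$$
\mathbb E_x(Y_T-\mathcal D)_+\le\theta\big(CK^{-2}+CK^4\eta^{1/2}+o(1)\big).
$$

**Proof.** We first localise. Let $f_1=f\mathbf 1_{B(x,2K^2\ell)}$, and define $\bar f_1$ and $Y_T^1$ from $f_1$ as above. The walk leaves $B(x,K^2\ell)$ by time $T$ with probability at most $CK^{-3}$. Inside that ball, $0\le\bar f-\bar f_1\le C\eta^2\theta/\ell^2$. Since $Y_T\le CK\theta$,
$$
\mathbb E_x|Y_T-Y^1_T|\le C\theta(K^{-2}+K\eta^2). \tag{3.7}
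$$

Let $\mathcal R=S[0,T)$ and $\mathcal R_i=S[im,(i+1)m)$ for $0\le i<T/m$. Here the walk is not stopped at $\tau$. Let $\mathbf e_i$ be the restriction of $\mathbf e_{\mathcal R}$ to $\mathcal R_i\setminus\bigcup_{j<i}\mathcal R_j$. Its mass satisfies $|\mathbf e_i|\le\operatorname{cap}\mathcal R_i$, and $\sum_i|\mathbf e_i|=\operatorname{cap}\mathcal R$. Since $\log m\sim\log T\sim2s$, Proposition 2.1 gives
$$
\mathbb E\sum_i\big||\mathbf e_i|-gm\big|
\le\mathbb E\Big[\sum_i\operatorname{cap}\mathcal R_i-\operatorname{cap}\mathcal R\Big]
+\mathbb E\sum_i|\operatorname{cap}\mathcal R_i-gm|=o(gT). \tag{3.8}
$$
Put
$$
\mathbf e:=\sum_{i:\,(i+1)m\le\tau}\mathbf e_i,\qquad
\beta(y):=\frac1n\sum_{u=m}^{n-1}\sum_zq_u(z-y)\mathbf e(z).
$$
Let $S'$ be an independent walk from $y$. By decomposing at its last visit to $\mathcal R$, we see that, given $S$, it hits $S[0,T\wedge\tau)$ before time $n$ with probability at least $n\beta(y)$.

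Let $\mathcal B_y$ be the event that $S'$ hits $A$ or leaves $B(r')$ before time $n$. If $f(y)>0$, then $h_A(y)<U(y)$, and so
$$
\mathbb P(\mathcal B_y)\le nU(y)+Cn/\ell^2\le C\eta^2. \tag{3.9}
$$
Define $b(y):=\frac1n\mathbb P(\mathcal B_y,\ S'[0,n)\cap\mathcal R\ne\emptyset\mid S)$. Then $h_{A\cup S[0,\tau)}\ge h_A+(\beta-b)_+$. Using $f^2-(f-t)_+^2\ge2ft-t^2$ at the points where $f_1>0$, we obtain
$$
\mathcal D\ge\frac1g\sum_yf_1\beta-\frac1g\sum_yf_1b-\frac1{2g}\sum_y\beta^2=:\mathcal D_1-\mathcal D_2-\mathcal D_3.
$$

By symmetry of $q_u$, $\mathcal D_1=g^{-1}\sum_z\bar f_1(z)\mathbf e(z)$. By (2.4), $\bar f_1$ has Lipschitz constant at most $C\|f\|_\infty/\sqrt n$. Its expected oscillation on $\mathcal R_i$ is therefore at most $C\|f\|_\infty\sqrt\eta$. We use (3.8) and allow for one incomplete segment, to get
$$
\mathbb E(Y_T^1-\mathcal D_1)_+\le C\|f\|_\infty\big(T\sqrt\eta+m+o(T)\big)\le\theta\big(CK\sqrt\eta+o(1)\big).
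$$

For $\mathcal D_2$, write $S'=y+S^0$ and average over $S$ first. By (2.6),
$$
n\,\mathbb Eb(y)\le\mathbb E\Big[\mathbf 1_{\mathcal B_y}\sum_zG(y+z-x)\,\mathbf e_{S^0[0,n)}(z)\Big].
$$
Put $\rho=2K^2\ell$. The sum of $G^{3/2}$ over any ball of radius $\rho$ is at most $C\rho$. Apply Hölder's inequality in $(y,S^0)$ with exponents $3$ and $3/2$, and then Minkowski's inequality in $z$. With (3.9) and Proposition 2.1, this gives
$$
n\sum_{y:\,f_1(y)>0}\mathbb Eb(y)\le C(\eta^2\rho^4)^{1/3}\rho^{2/3}\,\big\|\operatorname{cap}S^0[0,n)\big\|_{3/2}\le C\eta^{2/3}\rho^2gn.
$$
Thus $\mathbb E\mathcal D_2\le CK^4\eta^{2/3}\theta$.

For $\mathcal D_3$, note that $\sum_y\beta(y)\le\operatorname{cap}\mathcal R$ and $\max\beta\le C\operatorname{cap}\mathcal R/(nm)$. Hence $\mathbb E\mathcal D_3\le CgT^2/(nm)=o(\theta)$. These three bounds and (3.7) prove the lemma. ∎

### 3.3. Final step

**Proof of Proposition 3.1.** We have $e^{-\mathcal D}\le e^{-Y_T}+(Y_T-\mathcal D)_+$ and $w(x)\le e^{-\theta(M-1)}$. Given $M$, choose $K$ large and then $\eta$ small. For large $k$, Lemmas 3.2 and 3.3 give
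$$
\mathbb E_x\Big[e^{\Phi(A\cup S[0,\tau))-\Phi(A)};H_A\ge\tau\Big]\le e^{-\theta(M-1)}+\theta e^{-M}\le e^{-\theta(M-2)}.
$$
Apply this to $S^k,S^{k-1},\dots,S^1$ in turn, with $A=\bigcup_{j<i}S^j[0,\tau^j)$ for the walk $S^i$. The exponents telescope. Since $\Phi\ge0$, we get $p_{\mathbf x}(r')\le e^{\Phi(\emptyset)-k\theta(M-2)}$. By (3.1) and (2.1),
$$
-\log p_{\mathbf x}(r')\ge k(\mu-1)\frac{M-2}\mu-\frac s4(\mu^2-1)^2\frac{M+C}\mu\ge\gamma(s)\frac{M-C'}\mu,
$$
where $C'$ does not depend on $M$. As $\log(r'/r)=(M+2)/\mu$, it remains to take $M$ large. ∎

## 4. Lower bound

Set
$$
d:=\frac{k^{-1/3}}{\log k},\qquad \omega:=k^{1/3}\log^3k,\qquad r_j:=e^{s_0+j/\omega}\quad(0\le j\le3).
$$
For $z\ne0$, let $\mathcal C(z)$ be the cone of all $x\neq0$ with $\big|\frac x{|x|}-\frac z{|z|}\big|<d/2$. Up to radius about $r_0$ we keep the walks in disjoint cones. The following proposition handles the remaining scales.

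**Proposition 4.1.** *There are points $z_1,\dots,z_k$ with $r_0\le|z_i|\le r_1$ and disjoint cones $\mathcal C(z_i)$ with the following property. With probability at least $e^{-(1+o(1))I}$, the paths $S^i[0,\tau^i(R)]$ started at the $z_i$ are pairwise disjoint, and the part of the $i$-th path inside $B(r_2)$ lies in $\mathcal C(z_i)$ for every $i$.*

**Proof of the lower bound in Theorem 1.2.** Let $x_i\in B(k)$ be a lattice point nearest to $kz_i/(2|z_i|)$. Consider the probability of hitting $z_i$ before leaving $\mathcal C(z_i)\cap B(r_2)$, as a function of the starting point. It is harmonic in this set away from $z_i$, and it is bounded below within any fixed distance of $z_i$.

Apply Harnack's inequality along the axis of the cone, using at the point $y$ a ball of radius $c\min\{d|y|,|y-z_i|\}$. This is possible because $dk\to\infty$, and $O(s_0/d)$ balls suffice. So the probability from $x_i$ is at least $e^{-Cs_0/d}$.

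Follow these initial parts by the paths of Proposition 4.1. The resulting paths are disjoint. The additional cost in the exponent is $Cks_0/d=Ck^{4/3}s_0\log k$, which is $o(I)$ by (2.3). ∎

In the proof of the proposition we write $s=\log|x|$. All estimates are uniform in $s\ge s_0-1$. By (2.3), $(ks)^C/|x|\to0$ in this range for every fixed $C$.

### 4.1. The tilted walk

Define
$$
\hat\mu(s):=\mu_s+\omega e^{s_0-s},\qquad \psi(x):=\exp\int_{s_0}^{s}(\hat\mu(u)-1)\,du.
$$
The extra drift near $s_0$ will prevent returns to $B(r_3)$. By (2.2), $c/s\le\hat\mu-1\le k$ and $|\hat\mu'|\le\hat\mu-1$. Also $|\hat\mu''|\le Ck$. Taylor's formula gives
$$
\frac{\mathsf P\psi}\psi(x)=1+\frac{\hat\mu^2-1+\hat\mu'}{8|x|^2}+O\Big(\frac{k^3}{|x|^3}\Big)\ge1+\frac{\hat\mu(\hat\mu-1)}{10|x|^2}. \tag{4.1}
$$

The *tilted walk* jumps from $x$ to a neighbour $y$ with probability $Q(x,y)=\psi(y)/(8\mathsf P\psi(x))$. It is killed on entering $B(e^{s_0-1})$. Up to a stopping time $\sigma$ no later than the killing time, its density with respect to simple random walk is
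$$
\frac{\psi(S_\sigma)}{\psi(S_0)}\prod_{t<\sigma}\frac\psi{\mathsf P\psi}(S_t)\le\frac{\psi(S_\sigma)}{\psi(S_0)}. \tag{4.2}
$$

Fix a smooth non-decreasing function $\zeta$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $\kappa_1(s)=\zeta(\omega(s-s_0))$. We start the walk from the probability measure $\nu$ proportional to $\kappa_1'(s)|x|^{-4}$. This measure is supported on $r_0\le|x|\le r_1$, and $\nu(x)=(1+o(1))\kappa_1'(s)/(2\pi^2|x|^4)$.

**Lemma 4.2.** *The expected number of visits of the tilted walk to $x$ satisfies*
$$
\rho(x)\le(1+o(1))\frac2{\pi^2\mu_s|x|^2}.
$$

**Proof.** Put $\kappa(s)=\kappa_1(s)+2/s_0-1/s$. Regarding $\psi$ as a function of the radius, define
$$
\phi(x):=\frac4{\pi^2}\int_s^\infty\frac{\kappa(u)}{e^{2u}\psi(e^u)^2}\,du\ge0.
$$
The kernel $Q$ is reversible with respect to $\psi\mathsf P\psi$, with conductances $\psi(x)\psi(y)/8$. By Taylor's formula,
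$$
\frac18\sum_{y\sim x}\psi(x)\psi(y)\big(\phi(x)-\phi(y)\big)
=-\frac18\operatorname{div}(\psi^2\nabla\phi)+O\Big(\frac{k^3}{|x|^5}\Big)
=\frac{\kappa_1'(s)+s^{-2}}{2\pi^2|x|^4}+O\Big(\frac{k^3}{|x|^5}\Big).
$$
The term $s^{-2}$ absorbs the error, so the right-hand side is at least $(1-o(1))\nu(x)$. Thus the measure $\mathfrak m=\phi\psi\mathsf P\psi$ satisfies $\mathfrak m\ge\mathfrak mQ+(1-o(1))\nu$ for the killed chain. Iterating gives $\rho\le(1+o(1))\mathfrak m$.

By (2.2), $\hat\mu(u)\ge\mu_ss/u$ for $u\ge s$. Hence
$$
\mathfrak m(x)\le\frac{4+o(1)}{\pi^2|x|^2}\int_s^\infty e^{-2\int_s^u\hat\mu}\,du
\le\frac{4+o(1)}{\pi^2|x|^2}\int_s^\infty\Big(\frac su\Big)^{2s\mu_s}du
=\frac{2+o(1)}{\pi^2\mu_s|x|^2}.\qquad∎
$$

### 4.2. The skeleton

For a large constant $C_0$, fixed in Lemma 4.4, let
$$
n=n(x):=\frac{|x|^2}{(ks)^{10}},\qquad \Lambda=\Lambda(x):=\log(ks),\qquad a=a(x):=C_0\Lambda^2\sqrt n.
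$$
Then $\log n\sim2s$ and $\Lambda^9=o(s)$. On $B(x,5a)$, each of the functions $|x|,\psi,n,\Lambda,\mu_s$ is constant up to a factor $1+o(1)$.

We *mark* time $0$. We mark each later time $t$ with probability $1/n(S_t)$, using independent uniform variables. The position at a marked time is called a *mark*. A walk is stopped at its first mark outside $B(R)$, or when it leaves $B(2R)\setminus B(e^{s_0-1})$, whichever comes first.

The marked times cut the path into *pieces*. A piece that starts at $x$ and lasts $t$ steps is *regular* if it ends at a mark $y$, stays in $B(x,a)$, and satisfies
$$
ne^{-\Lambda^2}\le t\le\Lambda^2n,\qquad |y-x|\le\Lambda\sqrt t.
$$

Let $k'=k+\lceil k/\log k\rceil$. Denote by $\mathbf P$ and $\mathbf Q$ the laws of $k'$ independent marked and stopped walks started from $\nu$, simple and tilted respectively. By Lemma 4.2, the expected number of marks of one tilted walk at $x$ is at most
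$$
\nu(x)+\frac{\rho(x)}{n(x)}\le\hat\rho(x):=(1+o(1))\frac2{\pi^2\mu_s|x|^2n(x)}\le\frac{(ks)^{10}}{|x|^4}. \tag{4.3}
$$

The *skeleton* $\Sigma$ records the marked times, the marks, and which pieces are regular. We call it *good* if the following four conditions hold.

1. Every mark of a walk started at $z$ lies in $B(z,dr_0/10)$ or outside $B(r_3)$.
2. All pieces are regular.
3. For every mark $x$ of every walk, the other walks have no mark within distance $\sqrt n\,e^{-\Lambda^2}$ of $x$, and at most $\Lambda^6$ marks in $B(x,3a)$, counted with multiplicity.
4. At least $k$ walks have starting directions at distance at least $d$ from those of all other walks.

Let $\mathcal G$ be the event that $\Sigma$ is good.

**Lemma 4.3.** $\mathbf Q(\mathcal G)\to1$.

**Proof.** *Condition 1.* Let $\sigma$ be the exit time from $B(z,dr_0/10)$. At the first visit to $B(r_3)$ at or after time $\sigma$, we have $\psi\le C\psi(z)$. By (4.1) and (4.2), the tilted probability of such a visit is at most
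$$
C\,\mathbb E_ze^{-c\sigma\omega^2/r_0^2}\le C\,\mathbb P_z(\sigma\le dr_0^2/\omega)+Ce^{-cd\omega}\le Ce^{-c\log^2k}=o(1/k).
$$
So condition 1 holds with probability tending to one. From now on we need only consider marks with $|x|\ge r_0/2$.

*Condition 2.* Follow a piece from $x$ until it ends, leaves $B(x,a)$, or exceeds the duration $\Lambda^2n$. Up to that time the density (4.2) is at most $2$, and inside the ball the marking probability is $(1+o(1))/n$.

For simple random walk, each of the following has probability at most $Ce^{-c\Lambda^2}$: exceeding the duration inside the ball, leaving the ball earlier, and ending before time $ne^{-\Lambda^2}$. Ending at a given time $t$ with displacement above $\Lambda\sqrt t$ has probability at most $Cn^{-1}e^{-c\Lambda^2}$. Summing over $t\le\Lambda^2n$, we find that the piece is irregular with probability at most $Ce^{-c\Lambda^2}$.

*Condition 3.* Fix $x$. By (4.3), the first requirement fails at $x$ with probability at most $Ck\hat\rho(x)n^2e^{-4\Lambda^2}\le e^{-4\Lambda^2}$.

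Let $N_x$ be the number of marks of one walk in $B(x,3a)$. By (4.3), $\mathbf Q(N_x\ge1)\le C\hat\rho(x)a^4\le1/k'$. Starting from any $y$ in this ball, (4.2) bounds the expected number of further marks in it by
$$
\frac Cn\sum_{z\in B(x,3a)}G(z-y)\le C\Lambda^4.
$$
Markov's inequality and the strong Markov property now give $\mathbf Q(N_x>jC\Lambda^4)\le2^{-j}/k'$ for $j\ge0$. Hence $\mathbb E_{\mathbf Q}\,e^{cN_x/\Lambda^4}\le1+C/k'$. By independence of the walks, the second requirement fails at $x$ with probability at most $Ce^{-c\Lambda^2}$.

The expected number of marks with $|x|\ge r_0/2$ at which condition 2 or 3 fails is therefore at most
$$
Ck'\sum_x\hat\rho(x)e^{-c\Lambda^2}\le Ck\int_{s_0-1}^\infty(ks)^{10}e^{-c\log^2(ks)}\,ds\longrightarrow0.
$$

*Condition 4.* The expected number of walks whose direction is within $d$ of another is at most $Ck^2d^3=Ck/\log^3k$. This is $o(k'-k)$, so Markov's inequality applies. ∎

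For pieces $b,b'$ of different walks, let $A_{bb'}$ be the event that they intersect. Define
$$
W(\Sigma):=\sum_{\{b,b'\}}\mathbf P(A_{bb'}\mid\Sigma).
$$

**Lemma 4.4.** *Uniformly over good skeletons,*
$$
\mathbf P(\text{the }k'\text{ paths are pairwise disjoint}\mid\Sigma)\ge e^{-(1+o(1))W(\Sigma)}.
$$

**Proof.** Given a good $\Sigma$, the pieces are independent under $\mathbf P$. A piece from $x$ is a simple random walk bridge, conditioned to stay in $B(x,a)$ and reweighted by the product of $1-1/n(S_u)$ over its interior times. This weight is constant up to a factor $1+o(1)$, because $n$ has relative variation $O(\Lambda^2(ks)^{-5})$ on the ball.

By (2.5), each half of the bridge, read from its endpoint, has density at most $Ce^{2\Lambda^2}$ with respect to simple random walk. So the bridge leaves $B(x,a)$ with probability at most $Ce^{2\Lambda^2-c(C_0-1)^2\Lambda^2}$. We fix $C_0$ so large that this tends to zero. The law of each piece is then at most twice the law of the bridge.

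Pieces from $x$ and $x'$ can meet only if $x'\in B(x,3a)$. In that case, conditions 2 and 3 allow us to apply Lemma 2.3 with $D=2\Lambda(x)^2$. Using condition 3 again, we get for every piece $b$
$$
\sum_{b'}\mathbf P(A_{bb'}\mid\Sigma)\le C\Lambda^8/s\le\delta,
$$
where $\delta=o(1)$ does not depend on $b$ or $\Sigma$.

We use the local lemma in the following form ([EL75]; [AS16, Lemma 5.1.1]). Suppose that finitely many events $A$, with a dependency graph $\sim$, admit numbers $\xi_A\in[0,1)$ such that $\mathbb P(A)\le\xi_A\prod_{A'\sim A}(1-\xi_{A'})$. Then the probability that none of them occurs is at least $\prod_A(1-\xi_A)$.

Here two events are adjacent when they share a piece. Take $\xi_A=(1+5\delta)\mathbf P(A\mid\Sigma)$. For small $\delta$,
$$
\prod_{A'\sim A}(1-\xi_{A'})\ge1-2\delta(1+5\delta)\ge(1+5\delta)^{-1}.
$$
So the local lemma applies, and $\prod_A(1-\xi_A)\ge e^{-(1+C\delta)W}$. ∎

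**Lemma 4.5.** *Let $H(\mathbf Q\,|\,\mathbf P)$ denote relative entropy. Then*
$$
H(\mathbf Q\,|\,\mathbf P)+\mathbb E_{\mathbf Q}[W;\mathcal G]\le(1+o(1))\,I.
$$

**Proof.** Consider two independent marked simple random walks from $x$ and $x'$. Let $\alpha(x,x')$ be the probability that their first pieces are regular and intersect. By (4.2), the tilted probability that a piece from $x$ is regular, with given duration and endpoint, is at most $1+o(1)$ times the untilted one. The Markov property at marked times and the independence of the walks therefore give
$$
\mathbb E_{\mathbf Q}[W;\mathcal G]\le(1+o(1))\binom{k'}2\sum_{x,x'}\hat\rho(x)\hat\rho(x')\alpha(x,x'),
$$
where $r_0/2\le|x|,|x'|<R$.

Only $x'\in B(x,3a)$ contribute, and for these $\hat\rho(x')\sim\hat\rho(x)$. Let $\bar n\sim n(x)$ be the maximum of $n$ on $B(x,5a)$. Each of the two regular pieces ends no later than the first time its marking variable is below $1/\bar n$. These two times are geometric with mean $\bar n$, and they are independent of each other and of the walks. By Lemma 2.2,
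$$
\sum_{x'}\alpha(x,x')\le(1+o(1))\frac{\pi^2n(x)^2}{16s}.
$$
Insert (4.3) and replace $\sum_x|x|^{-4}$ by $2\pi^2\int ds$. This gives
$$
\mathbb E_{\mathbf Q}[W;\mathcal G]\le(1+o(1))\int_{s_0-1}^{L}\frac{k^2}{4s\mu_s^2}\,ds. \tag{4.4}
$$

The relative entropy of one tilted step from $x$ is $(1+o(1))|\nabla\log\psi|^2/8=(1+o(1))(\hat\mu-1)^2/(8|x|^2)$. The starting points and the marking rule contribute no entropy. By Lemma 4.2,
$$
H(\mathbf Q\,|\,\mathbf P)\le(1+o(1))\,k\int_{s_0-1}^{L+1}\frac{(\hat\mu(s)-1)^2}{2\mu_s}\,ds. \tag{4.5}
$$
By (2.2) and (2.3), the extra drift satisfies
$$
k\int_{s_0-1}^\infty\frac{\omega^2e^{2(s_0-s)}}{\mu_s}\,ds\le Ck^{4/3}s_0^{1/3}\log^6k=o(I).
$$
By Cauchy–Schwarz, replacing $\hat\mu(s)$ with $\mu_s$ in (4.5) changes the right-hand side by $o(I)$. Now add (4.4), and use (2.1) and (2.3). ∎

### 4.3. Final step

**Proof of Proposition 4.1.** Let $\mathcal N$ be the event that $\mathcal G$ holds and the $k'$ paths are pairwise disjoint. Put $X=\log(d\mathbf Q/d\mathbf P)$. By Lemma 4.4,
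$$
\mathbf P(\mathcal N)\ge\mathbb E_{\mathbf Q}\big[e^{-X-(1+o(1))W};\mathcal G\big].
$$
Since $t\log t\ge-1$, we have $\mathbb E_{\mathbf Q}[X;\mathcal G]\le H(\mathbf Q\,|\,\mathbf P)+1$. Apply Jensen's inequality under $\mathbf Q(\cdot\mid\mathcal G)$. With Lemmas 4.3 and 4.5, it gives $\mathbf P(\mathcal N)\ge e^{-(1+o(1))I}$.

On $\mathcal N$ every path reaches the complement of $B(R)$. We have $a(x)/|x|=o(1/\omega)$ and $1/\omega=o(d)$. So by conditions 1 and 2, a walk started at $z$ visits $B(r_2)$ only within $B(z,dr_0/5)\subset\mathcal C(z)$. By condition 4, some $k$ of the walks have disjoint cones.

There are at most $2^{k'}=e^{o(I)}$ ways to choose these walks. Take a union bound over the choices, and then condition on the starting points. This produces deterministic points $z_1,\dots,z_k$ with the required property. ∎

## 5. A fixed number of walks

In this section constants may depend on $k$. We first need a bound showing that two different pairs rarely meet at nearby scales.

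**Lemma 5.1.** *Let $S,S'$ be independent walks with arbitrary starting points, and let $2\le t\le t'$. Then $Z:=\mathbb P(S[0,\infty)\cap S'[t,t']\ne\emptyset\mid S')$ satisfies*
$$
\|Z\|_{3/2}\le C\,\frac{1+\log(t'/t)}{\log t}.
$$

**Proof.** By the triangle inequality it suffices to treat $t'=2t$. The set $\mathcal R=S'[t,2t]-S'_t$ is independent of $S'_t$. By (2.6), $Z=\sum_zG(S'_t+z-S_0)\mathbf e_{\mathcal R}(z)$. The bounds on $G$ and $q_t$ give $\sup_y\|G(S'_t+y)\|_{3/2}\le C/t$. Minkowski's inequality, applied given $\mathcal R$, yields $\|Z\|_{3/2}\le Ct^{-1}\|\operatorname{cap}\mathcal R\|_{3/2}\le C/\log t$. ∎

Write $\tau_j=\tau(e^j)$, separately for each walk. Let $\mathcal N_j$ be the event in Theorem 1.3 with $R=e^j$, and let $a_j=\mathbb P(\mathcal N_j)$. Put $b=b_j=\lceil j^{1/10}\rceil$.

**Lemma 5.2.** *There is a sequence $0\le\alpha_j\le C(\log j)/j$, independent of $k$, $\mathcal E$ and $\mathbf x$, such that for large $j$,*
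$$
a_{j+1}=(1-|\mathcal E|\alpha_j)\,a_j+O\big(j^{-1.3}a_{j-6b}+e^{-cb}\big). \tag{5.1}
$$
*This remains true, with the same constants, after conditioning on the paths up to $\tau_J$ for any $J\le j-6b$.*

**Proof.** Call a probability *negligible* if it is $O(e^{-cb})$. We use two standard facts for levels $j-5b\le i\le j$.

- After $\tau_i$, a walk returns to $B(e^{i-b}+1)$ with negligible probability.
- Given the walks up to $\tau_{i-b}$, the law of their positions at $\tau_i$ has density $1+O(e^{-b})$ with respect to the corresponding law for walks from the origin. This follows from Harnack's inequality and the difference estimates [L91, §1.7]. We refer to it as *mixing*.

For $\mathsf e=\{u,v\}$, let $V^{\mathsf e}_{i,i'}$ be the event that $S^u[\tau_i,\tau_{i'}]$ and $S^v[\tau_i,\tau_{i'}]$ intersect. For walks from the origin, $e^{2i-b}\le\tau_i\le\tau_{i'}\le e^{2i'+b}$ outside a negligible event. So for windows $[i,i']$ contained in $[j-5b,j+1]$, Lemma 5.1 gives
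$$
\mathbb P(V^{\mathsf e})\le Cb/j,\qquad
\mathbb P(V^{\mathsf e}\cap V^{\mathsf e'})\le C(b/j)^{3/2}\quad(\mathsf e\ne\mathsf e'). \tag{5.2}
$$
For disjoint edges, the second bound follows from independence. For edges with a common vertex, condition on the common walk and use $\mathbb E[ZZ']\le\|Z\|_{3/2}^{3/4}\|Z'\|_{3/2}^{3/4}$, which holds for $0\le Z,Z'\le1$.

Let $D^{\mathsf e}=V^{\mathsf e}_{j-3b,j+1}\setminus V^{\mathsf e}_{j-3b,j}$, and let $\alpha_j$ be its probability for walks from the origin. Up to negligible events,
$$
D^{\mathsf e}\subset V^{\mathsf e}_{j-b,j+1},\qquad
\mathcal N_j\setminus\mathcal N_{j+1}=\mathcal N_j\cap\bigcup_{\mathsf e\in\mathcal E}D^{\mathsf e}.
$$
Repeating the first inclusion and the first bound of (5.2) with $\lceil2\log j\rceil$ in place of $b$ gives $\alpha_j\le C(\log j)/j$. By mixing, (5.2) and the Bonferroni inequalities,
$$
\mathbb P\Big(\mathcal N_{j-4b}\cap\bigcup_{\mathsf e}D^{\mathsf e}\Big)=a_{j-4b}\big(|\mathcal E|\alpha_j+O((b/j)^{3/2})\big). \tag{5.3}
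$$

It remains to replace $j-4b$ by $j$ on both sides of (5.3). Up to a negligible event, $\mathcal N_{j-4b}\setminus\mathcal N_j$ is contained in $\mathcal N_{j-6b}\cap\bigcup_{\mathsf e'}V^{\mathsf e'}_{j-5b,j}$. By mixing,
$$
0\le a_{j-4b}-a_j\le C(b/j)\,a_{j-6b}+Ce^{-cb}.
$$
This handles the right-hand side.

For the left-hand side, intersect the same event with $D^{\mathsf e}$. The terms with $\mathsf e'\ne\mathsf e$ contribute at most $C(b/j)^{3/2}a_{j-6b}$. If $\mathsf e'=\mathsf e$, then $V^{\mathsf e}_{j-3b,j}$ fails, so the earlier meeting point lies in $B(e^{j-3b})$. Up to a negligible event, both $V^{\mathsf e}_{j-5b,j-2b}$ and $V^{\mathsf e}_{j-b,j+1}$ then occur. Applying mixing twice bounds this contribution by $C(b/j)^2a_{j-6b}$.

This proves (5.1). Every estimate is uniform in the paths before $\tau_{j-6b}$, which gives the last assertion. ∎

**Proof of Theorem 1.3.** Let $\Pi_j=\exp(-\sum_{j_0\le i<j}\alpha_i)$ for a fixed large $j_0$, and put $u_j=a_j\Pi_j^{-|\mathcal E|}$. Since $\Pi_j\ge e^{-C\log^2j}$, (5.1) gives
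$$
|u_{j+1}-u_j|\le Cj^{-1.3}u_{j-6b}+Ce^{-cb}. \tag{5.4}
$$
The coefficients are summable, so $u_j$ is bounded and converges.

Suppose that $a_j>0$ for all $j$. We show that the limit is positive. Choose paths that respect the constraints in $\mathcal E$ until they leave a large cube. Continue them along straight lines, and then turn these lines away from each other, outermost first. This gives infinite admissible paths that eventually follow rays in distinct directions.

Condition the walks to follow these paths up to $\tau_J$, and denote the conditional probability of $\mathcal N_j$ by $a'_j$. Put $J'=J+\lceil J^{1/5}\rceil$. Then $a'_{J'}\to1$ as $J\to\infty$, for three reasons.

- Each prescribed path has $O(e^J)$ sites, all at distance at least $ce^J$ from the other endpoints. Another walk therefore hits it with probability $O(e^{-J})$.
- With probability tending to one, the first $e^{2J}/J$ steps of each continuation stay within distance $e^JJ^{-1/4}$ of its start, and no other continuation enters that ball.
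- By Lemma 5.1, the remaining parts meet before $\tau_{J'}$ with probability $O(J^{-4/5})$.

The sequence $u'_j=a'_j(\Pi_{J'}/\Pi_j)^{|\mathcal E|}$ is at most $1$ on $[J,J']$, and it satisfies (5.4) for $j\ge J'$. Its total variation after $J'$ therefore tends to zero as $J\to\infty$. So it has a positive limit for large $J$. The conditioning event has positive probability, and hence $\lim u_j>0$.

This argument does not depend on the convention at time $0$. It therefore applies to the event in Theorem 1.1, and shows that its probability at $R=e^j$ is asymptotic to a positive multiple of $\Pi_j$. By Theorem 1.1, $\Pi_j\sim cj^{-1/2}$ with $c>0$. This proves the theorem for $R=e^j$, and monotonicity in $R$ gives the general case.

Finally, $p_k(R)$ is a maximum over finitely many starting configurations. One of them consists of $k$ distinct points on a coordinate axis, and these admit disjoint straight paths to infinity. Hence $c_k>0$. ∎

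For bounded $k$, this gives $-\log p_k(R)=\frac{k(k-1)}4\log L+O(1)$, while $F(k/L)=\log L+O(1)$. This completes the proof of Theorem 1.2.
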